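\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\GL}{\op{GL}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\Mp}{\op{Mp}}
\newcommand{\SO}{\op{SO}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Rep}{\op{Rep}}
\newcommand{\Wh}{\op{Wh}}
\newcommand{\tr}{\op{tr}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\HH}{\mathcal{H}}

\title[An integral Shimura correspondence]{An integral Shimura correspondence for the 2-adic metaplectic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

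\begin{abstract}
Over a finite extension of $\Q_2$, a Fourier--Jacobi coefficient of a small representation of a large orthogonal group is shown to give an equivalence between the genuine smooth representations of $\Mp_{2n}$ and the smooth representations of the two forms of $\SO_{2n+1}$. The equivalence covers every block and commutes with parabolic induction. It is defined over $\Z[1/2,\mu_{2^\infty}]$, and therefore in every characteristic other than $2$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a $p$-adic field, $W$ a symplectic space of dimension $2n$ over $F$, and $H=\Mp(W)$ the metaplectic group. Let $G^+$ be the split group $\SO_{2n+1}(F)$ and $G^-$ its nonsplit inner form.

In \cite{GS1}, Gan and Savin use the theta correspondence to match the irreducible genuine complex representations of $H$ with those of $G^+$ and $G^-$. That bijection does not come from an equivalence of categories: for $n=1$, it sends the odd Weil representation, which is cuspidal, to the Steinberg representation. Equivalences have instead been found one block at a time, by computing Hecke algebras. For odd $p$, the blocks of the two Weil representations are treated in \cite{GS2}. Wood \cite{Wo} treats the even block over $\Q_2$, and Takeda and Wood \cite{TW} treat both blocks over every $F$. Heiermann and Wu \cite{HW} compare the affine Hecke algebras of all Bernstein blocks and obtain an equivalence of the complex categories.

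These arguments need complex coefficients. Modulo a prime $\ell$, different Bernstein blocks are linked by congruences, cuspidal representations need not be projective, and the affine Hecke algebras no longer describe the category. The modular theta correspondence is known to be a bijection for almost all $\ell$, but it can fail to be one \cite{Tr2}.

This paper shows that, for $p=2$, the correspondence holds integrally and for all blocks at once. Put $R=\Z[1/2,\mu_{2^\infty}]$. A single explicit bimodule $\Omega$ is constructed for which $\sigma\mapsto(\Omega\otimes\sigma)_H$ is an equivalence
$$\Rep_R^{\rm gen}(H)\;\simeq\;\Rep_R(G^+)\times\Rep_R(G^-)$$
commuting with parabolic induction and Jacquet functors (Theorem \ref{main}). Consequently, the two sides have the same integral Bernstein center and, for every odd $\ell$, the same $\ell$-blocks, decomposition numbers, and extension groups.

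The construction rests on a fact peculiar to residual characteristic 2: the group $\GL_d(F)$ has self-dual cuspidal representations $\tau$ for every odd $d$, cf.\ \cite{Ad}, \cite{Pr}. Take $d>2n+1$, and let $\theta_m$ be the representation of $\SO_{2md+1}(F)$ that is Aubert dual to the discrete series with parameter $\tau\boxtimes S_{2m}$. Then $\Omega$ is a Fourier--Jacobi coefficient of $\theta_{n+2}$ attached to the partition
$$\big(d^{\,4},\;(d-1)^{2n},\;1^{2n+1}\big).$$
It behaves like a Weil representation twisted by $\tau$. Because $\tau$ is too large to interact with $H$ or $G^\pm$, the boundary terms of Kudla's filtration disappear, and the odd torsion in each of these groups acts freely.

Several ideas are borrowed. Fourier coefficients of small representations are used as kernels by Ginzburg \cite{Gi} and Jiang \cite{Ji}, and partitions of a similar shape are used for higher covers by Friedberg and Ginzburg \cite{FG}. The method of deforming a grading is that of Gomez, Gourevitch, and Sahi \cite{GGS}. The formulas in Section 3 are modeled on those of Kudla \cite{Ku} and of Gomez and Zhu \cite{GZ} for the Weil representation. The passage from $\C$ to $R$ adapts a criterion of Brou\'e \cite{Br} for finite groups.

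Section 1 collects the results that are quoted and sets up the calculus of Whittaker coefficients. In Section 2, the representation $\theta_m$ is shown to be small and its minimal types are studied. In Section 3, the kernel is defined, and its Jacquet modules and two of its Whittaker coefficients are computed. In Section 4, the equivalence is proved, first on cuspidal representations, then over $\C$, and finally over $R$.

\section{Preliminaries}

From now on, $F$ is a finite extension of $\Q_2$ with uniformizer $\varpi$ and residue field $\F$, and $\psi$ is a nontrivial additive character of $F$. The ring $R\subset\C$ is a Dedekind domain containing $\sqrt2$ and the values of $\psi$. Its fraction field is $L$. The irreducible $a$-dimensional representation of $\op{SL}_2$ is $S_a$, and $\nu=|\det|$.

\subsection{Representations and Hecke Algebras}\label{reps}

Representations are smooth. Normalized parabolic induction and Jacquet functors are written $i$ and $r$, and a representation is \emph{cuspidal} if its proper Jacquet modules vanish. Twisted coinvariants under a unipotent group are exact, commute with extension of scalars, and preserve torsion-freeness. For a torsion-free representation, their vanishing may therefore be checked over $\C$.

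For a linear reductive group, the following hold over $R$ by \cite[Corollaries 1.3--1.5]{DHKM} and \cite{Da}: second adjointness is valid, induction preserves finite generation, and finitely generated representations are noetherian. For $\Mp(W)$, only the complex versions are quoted, cf.\ \cite{KS}.

Let $\HH(G)$ be the convolution algebra of locally constant, compactly supported, $R$-valued functions on $G$, taken to be genuine if $G$ is metaplectic. The measure gives volume 1 to some open pro-2 subgroup. The letter $K$ denotes a small open pro-2 subgroup, and $e_K$ is its idempotent. The functional $\tr(f)=f(1)$ is a trace.

\begin{prop}\label{broue}
Let $A$ and $B$ be finite products of such algebras and $\Omega$ a torsion-free $(A,B)$-bimodule. Suppose that each $\Omega e_K$ is finitely generated and projective over $A$, that each $e_K\Omega$ is finitely generated and projective over $B$, and that $\Omega_\C$ is invertible. Then $\Omega$ is invertible.
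\end{prop}

\begin{proof}
Consider the ring $T=\{t\in B_L:\Omega t\subset\Omega\}$. Since $\Omega_\C$ is invertible, $e_KT=\Hom_A(\Omega e_K,\Omega)$. This right $B$-module is a summand of a finite sum of modules $e_{K'}\Omega$, so it is finitely generated and projective. A dual basis gives
$$e_K=\sum u_jx_j,\qquad u_j\in e_KT,\qquad x_j\cdot e_KT\subset B.$$
For $t\in e_KT$, each $tu_j$ lies in $e_KT$, so
$$t(1)=\tr(te_K)=\sum\tr(x_j\,tu_j)\in R.$$
As $e_KT$ is stable under right translation, all values of $t$ lie in $R$. Hence $T=B$, and $\Omega\otimes_B-$ is fully faithful on the generators $Be_K$. By symmetry, $Ae_K=\Hom_B(e_K\Omega,\Omega)$, which is a summand of a finite sum of modules $\Omega e_{K'}$. The latter therefore form a family of finitely generated projective generators.
\end{proof}

\subsection{Weil Representation}\label{weil}

For a symplectic space $E$, let $\omega_E$ be the Schr\"odinger representation of its Heisenberg group on $R$-valued functions. The Stone--von Neumann theorem holds over $R$ with the usual proof, cf.\ \cite{Tr1}: a representation $N$ with central character $\psi$ has the form $M\otimes\omega_E$, and $N_I=M\otimes\omega_{I^\perp/I}$ for isotropic $I$.

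Suppose that a group acts compatibly on $N$ and preserves an orthogonal decomposition $E=E^0\oplus E'$ and two Lagrangians $I,I'$ of $E'$. The intertwining integral gives
\begin{equation}\label{lagr}
N_I\cong N_{I'},
\end{equation}
equivariantly up to a \emph{positive} character, meaning one with values in $2^{\Z/2}$.

If $E=W\otimes V$ with $V$ quadratic, then $\omega_E$ is the Weil representation of $\Mp(W)\times\op{O}(V)$, and the mixed models give the following. For $X\subset V$ isotropic, the coinvariants under $W\otimes X$ form the Weil representation for $X^\perp/X$, with $\GL(X)$ acting by $\nu^{\dim W/2}$. For $Y\subset W$ isotropic, the coinvariants under $Y\otimes V$ form the Weil representation for $Y^\perp/Y$, with the cover of $\GL(Y)$ acting by $\chi_V\nu^{\dim V/2}$. The unitary character $\chi_V$ depends only on the discriminant of $V$ and the parity of its dimension.

\subsection{Langlands Parameters}\label{llc}

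The following facts about complex representations will be used. They rest on Arthur's classification \cite{Ar}, whose remaining inputs are supplied in the preprints \cite{AGIKMS} and \cite{HD}. A cuspidal representation $\rho$ of $\GL_j(F)$ is identified with its parameter. A discrete parameter has \emph{no gaps} if it contains $\rho\boxtimes S_{a-2}$ whenever it contains $\rho\boxtimes S_a$ with $a>2$.

\begin{enumerate}[ (L1)]
\item The parameter $\phi_\sigma$ of an irreducible cuspidal representation $\sigma$ of a special orthogonal, symplectic, or metaplectic group is discrete with no gaps. Let $\rho$ be self-dual and $a\geq1$. If $\rho\nu^{(a+1)/2}\rtimes\sigma$ is reducible, then $\rho\boxtimes S_a\subset\phi_\sigma$. For symplectic and metaplectic groups, it is reducible when $a$ is maximal with $\rho\boxtimes S_a\subset\phi_\sigma$. See \cite{Mo}, \cite{Xu}, \cite{GS1}, \cite{HW}.

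\item Let $\phi$ be a discrete symplectic parameter of dimension $2n$ with no gaps. The groups $G^+$ and $G^-$ together have $c(\phi)=2^b$ cuspidal representations with parameter $\phi$, where $b$ counts the summands $\rho\boxtimes S_1$ \cite{Mo}. The group $H$ has at least $c(\phi)$. Indeed, remove from $\phi$ its largest summand $1\boxtimes S_a$, if there is one. The cuspidal representations with the resulting parameter have first occurrences on $H$ with parameter $\phi$, and these are distinct and cuspidal \cite{AG}.

\item Let $\op{m}(\pi_1,\pi_2)$ be the Bessel multiplicity for an odd and an even special orthogonal group. For tempered parameters $\phi_1,\phi_2$, exactly one pair $(\pi_1,\pi_2)$ on the relevant pure inner forms has nonzero multiplicity, and that multiplicity is 1. Its member $\pi_2$ is given by the character
$$\phi'\mapsto\varepsilon(\phi_1\otimes\phi')\det\phi'(-1)^{\dim\phi_1/2}$$
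on orthogonal summands $\phi'$ of $\phi_2$ \cite{Wa}. The multiplicity of a standard module equals that of its tempered part \cite[Proposition 1.3]{MW}.
\end{enumerate}

\subsection{Whittaker Coefficients}\label{whit}

Let $Z$ be a quadratic space and $\g=\mf{so}(Z)$, identified with its dual by the trace form. Let $\Pi$ be a representation of $\SO(Z)$. An element $s\in\g$ that is diagonalizable with rational eigenvalues defines a grading $\g=\bigoplus\g^s_a$. Each $\varphi\in\g^s_{\geq-2}$ gives a character $\exp\xi\mapsto\psi\langle\varphi,\xi\rangle$ of $\exp\g^s_{>1}$. Denote the corresponding coinvariants by $\Pi[s,\varphi]$.

The component $f$ of $\varphi$ in degree $-2$ is its \emph{leading term}. The Heisenberg group of $\g_1^s$, for the possibly degenerate form $\langle f,[\;,\,]\rangle$, acts on $\Pi[s,\varphi]$.

\subsubsection{Exchange of Roots}

Let $(e,h,f)$ be an $\mf{sl}_2$-triple, and let $z$ be a rationally diagonalizable element commuting with it. Consider the \emph{path} $s_t=h+tz$ for $t\geq0$. Eigenvalues of $z$ are called \emph{weights}, and those of $s_t$ are \emph{degrees at time} $t$. The symbols $t\pm$ denote times just after and just before $t$.

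An element of the centralizer $\g^e$ with $h$-degree $a$ and weight $-w<0$ has degree $-1$ at time $(a+1)/w$ and degree $-2$ at time $(a+2)/w$. It is said to \emph{enter} at the first time and to \emph{mature} at the second. Let $\mf y_t$ be the span of the elements entering at time $t$. For $t>0$,
\begin{equation}\label{degone}
\g_1^{s_t}=\mf a^-\oplus\mf a^0\oplus\mf a^+\oplus\mf r.
\end{equation}
Here $\mf a^-,\mf a^0,\mf a^+$ are the parts of $\g_1^{s_t}\cap[e,\g]$ of negative, zero, and positive weight. The space $\mf r=\g_1^{s_t}\cap\g^f$ is the radical; it has positive weights and is dual to $\mf y_t$. The spaces $\mf a^\pm$ are isotropic and dual to each other, and $\mf a^0$ is nondegenerate and independent of $t$.

\begin{lemma}\label{exchange}
Let $\varphi=f+y$, where $y$ is a sum of elements that enter before $t$ and mature after $t$. Then $\Pi[s_{t-},\varphi]$ is the space of compactly supported sections of a sheaf on $\mf y_t$ whose stalk at $y'$ is $\Pi[s_{t+},\varphi+y']$. It vanishes only if $\Pi[s_t,\varphi]$ does.

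The identification commutes with the Heisenberg group of $\mf a^0$. It commutes with $\exp\xi$, for $\xi\in\g^f$ of positive degree, whenever this element fixes the restriction of $\varphi$ to $\g^{s_t}_{\geq1}$. Up to a positive character, it commutes with the common centralizer of $h$, $z$, and $\varphi$.
\end{lemma}

\begin{proof}
Put $N=\Pi[s_t,\varphi]$. Then $\Pi[s_{t-},\varphi]=N_{\mf a^-}\cong N_{\mf a^+}$ by \eqref{lagr}. A smooth representation of the vector group $\mf r$ is a sheaf on $\mf y_t$, and the stalks of $N_{\mf a^+}$ are the stated spaces. An element $\exp\xi$ as above commutes with the whole Heisenberg action on $N$. The other assertions follow from Section \ref{weil}.
\end{proof}

At the start of the path, $\Pi[s_{0+},f]$ is the space of coinvariants of $\Pi[h,f]$ under the part of $\g_1^h$ of positive weight. For large $t$, $\Pi[s_t,f]$ is the $[h,f]$-coefficient of the unnormalized Jacquet module defined by $z$.

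If $\Pi[s_t,\varphi]\neq0$, the lemma may be iterated in two directions. \emph{Running backward} gives $\Pi[h,f]\neq0$. If $y\neq0$, one may also \emph{run forward}, choosing a nonzero stalk at each step, until the first time $t'$ at which a component matures. This gives a nonzero coefficient for $s_{t'}$ with leading term $f+y'$, where $0\neq y'\in\g^e$.

\subsubsection{Height}

Say that $\Pi$ has \emph{height at most} $b$ if $\Pi[h,f]=0$ for every triple with $f^b\neq0$ on $Z$. When $f^b=0$, define
$$D_f(y)=\sum_{i=0}^{b-1}f^iyf^{b-1-i},\qquad\mf t_f=\g^e\cap\ker D_f\cong\ker D_f/[f,\g].$$
The map $D_f$ is the derivative of the $b$th power, so $\mf t_f$ embeds in $\op{Ext}^1(Z,Z)$ taken over $F[T]/(T^b)$. Between Jordan blocks, or \emph{strings}, of lengths $a$ and $a'$, this group has dimension $\min(a,a',b-a,b-a')$. Hence, if $b\geq3$ is odd and $Z=(U\otimes S_b)\oplus(W\otimes S_{b-1})\oplus V$, then
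\begin{equation}\label{tangent}
\mf t_f=\mf{sp}(W)\oplus\mf{so}(V)\oplus(W\otimes V),
\end{equation}
where the summands have $h$-degrees $0$, $0$, and $b-2$.

\begin{lemma}\label{height}
Suppose that $\Pi$ has height at most $b$.
\begin{enumerate}[ \mbox{ } 1.]
\item $\Pi[s,\varphi]=0$ whenever the leading term $f$ of $\varphi$ satisfies $f^b\neq0$.
\item Suppose that $f^b=0$ and that $\Pi[s_{t+},f+y]\neq0$ for some nonzero $y\in\mf y_t$. Then $\mf t_f$ contains a nonzero element entering at a time $\geq t$. If the weights are integers, it may be taken to mature by time $t+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, use descending induction on the dimension of the orbit of $f$, and suppose that $\Pi[s,\varphi]\neq0$. Write $s=h+z$ by the graded Jacobson--Morozov theorem. Components of $\varphi$ of degree $\geq-1$ may be dropped. Since $\g=\g^e\oplus[f,\g]$, successive conjugations by elements of positive degree bring $\varphi$ to the form $f+y$ with $y\in\g^e$. If $y=0$, running backward contradicts the hypothesis. Otherwise, running forward gives a leading term $f+y'\neq f$ in the Slodowy slice at $f$. Its orbit has $f$ in its boundary, contrary to the inductive hypothesis.

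For the second part, run forward. The first part gives $(f+y')^b=0$. The component of $y'$ whose weight is closest to zero appears only linearly in that weight of the expansion, so it lies in $\mf t_f$.
\end{proof}

\section{A Small Representation of $\SO_{2\lowercase{md}+1}(F)$}

Fix $n\geq1$ and an odd integer $d>2n+1$. The same $d$ will be used for all smaller ranks. Let $Z_m$ be the sum of the line $\langle1\rangle$ and $md$ hyperbolic planes.

\subsection{Definition}

Let $I^+$ be the pro-unipotent Iwahori subgroup of $\GL_d(F)$, with the character
$$\lambda_0(x)=(-1)^{\op{Tr}_{\F/\F_2}(x_{12}+\dots+x_{d-1,d}+\varpi^{-1}x_{d1})}.$$
Extend $\lambda_0$ trivially to $F^\times$ and to the usual element $\gamma$ that normalizes $I^+$ and satisfies $\gamma^d=\varpi$. Compact induction gives a simple supercuspidal representation $\tau$ of depth $1/d$, and $\lambda_0$ occurs in no noncuspidal irreducible representation \cite{KL}. Since $\lambda_0$ takes the values $\pm1$, the representation $\tau$ is self-dual and defined over $R$. It is orthogonal because $d$ is odd. Its central character is trivial, and its Whittaker coinvariants are free of rank one by Mackey's formula.

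Let $\delta_m$ be the discrete series of $\SO(Z_m)$ with parameter $\tau\boxtimes S_{2m}$. Its only cuspidal Jacquet module is $\tau\nu^{m-1/2}\otimes\dots\otimes\tau\nu^{1/2}$, cf.\ \cite{Ta}, \cite{Xu}. Define $\theta_m$ to be its Aubert dual \cite{Au}. This is the unique irreducible subrepresentation of
$$\tau\nu^{1/2-m}\times\dots\times\tau\nu^{-1/2}\rtimes1.$$
Writing $r_j$ for the Jacquet functor along $\GL_j$, one has
\begin{equation}\label{jacq}
r_j\theta_m=0\;\text{ unless }d\mid j,\qquad r_d\theta_m=\tau\nu^{1/2-m}\otimes\theta_{m-1}.
\end{equation}
For $1<l\leq m$, $r_{ld}\theta_m$ is the product of $\theta_{m-l}$ and a noncuspidal irreducible representation of $\GL_{ld}(F)$.

Integral forms are needed only for $m\leq2n+4$. For the largest $m$, uniqueness shows that $\theta_m$ is defined over $L$; intersect it with the induced representation over $R$. Then define $\theta_{m-1}$ recursively as the Whittaker coinvariants of $r_d\theta_m$. Formula \eqref{jacq} persists over $R$, because a representation of the mirabolic group with only one nonzero derivative, the highest, is induced from that derivative. Frobenius reciprocity embeds $\theta_0$ in $R$. After tensoring with a fractional ideal, it may be assumed that $\theta_0=R$.

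\subsection{Height}

\begin{prop}\label{small}
The representation $\theta_m$ has height at most $d$.
\end{prop}

\begin{proof}
Work over $\C$ and use induction on $m$. Let $b$ be the greatest length of a string among all triples with $\theta_m[h,f]\neq0$, and suppose that $b>d$. By \cite{JLS}, the special expansion of a partition that occurs also occurs. Special partitions of type B have odd largest part, so $b$ is odd.

Write $f=f_1+f_2$, where $f_1$ is one nondegenerate string of length $b$. Running backward along $h_1+th_2$ from time $1-$ shows that the Bessel module $\theta_m[h_1,f_1]$ is nonzero. It is a representation of $\SO(V)$, with $\dim V=2md+1-b$.

This module is cuspidal. Indeed, let $z$ have weights $1,0,-1$ on a decomposition $V=X\oplus V'\oplus X^*$. Taking the stalks at $0$ up to time 1 gives its Jacquet module along $X$. By \eqref{tangent}, no element of $\mf t_{f_1}$ enters later, so by Lemma \ref{height} all later sheaves are supported at $0$. The Jacquet module is therefore $(r_X\theta_m)[h_1,f_1]$, which vanishes by induction. This also excludes the case in which $V$ is a hyperbolic plane.

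Let $\rho$ be an irreducible summand of the Bessel module. As $\rho$ is cuspidal, $\op{m}(\cdot,\rho)$ is additive. In Aubert's formula $\theta_m=\sum\pm\, i_Pr_P\delta_m$, the terms are standard modules. Those with tempered part $\delta_j$ are indexed by the compositions of $m-j$, and their signs sum to zero if $m-j\geq2$. By (L3),
$$0\neq\op{m}(\theta_m,\rho)=\pm\big(\op{m}(\delta_m,\rho)-\op{m}(\delta_{m-1},\rho)\big).$$
For $\phi_1=\tau\boxtimes S_{2j}$, the character in (L3) takes the value $(-1)^{\min(2j,a)}$ on $\tau\boxtimes S_a$, with $a$ odd, and the value 1 on every other irreducible orthogonal parameter. The characters for $j=m$ and $j=m-1$ must differ, so $\phi_\rho$ contains some $\tau\boxtimes S_a$ with $a\geq2m-1$. Then $\dim V\geq(2m-1)d$, so $b\leq d+1$. As $b$ and $d$ are odd, this is a contradiction.
\end{proof}

\subsection{Minimal Types}

For a point $x$ of the building of $\SO(Z_m)$, let $P_x\supset P_x^+$ be the Moy--Prasad subgroups of depths $1/d$ and $(1/d)+$. For $m\geq1$, the representation $\theta_m$ has depth $1/d$ \cite{MP2}. Its \emph{minimal types} are the pairs $(x,\lambda)$ in which $\lambda$ is a character of $P_x/P_x^+$ occurring in $\theta_m$.

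\begin{prop}\label{rank}
If an element $g$ of finite odd order fixes a minimal type of $\theta_m$, then $d$ divides the rank of $g-1$ on $Z_m$.
\end{prop}

\begin{proof}
The point $x$ defines a norm on $Z_m$. The associated graded space $\bar Z$ is free over $\F[\varpi^{\pm1}]$ and carries a quadratic form $\bar q$. In a basis adapted to an apartment, $\bar q=x_0^2+\sum x_ix_{-i}$. Its polar form $\bar B$ is alternating, with radical spanned by $e_0$. The group $P_x/P_x^+$ is the part of $\bigwedge^2\bar Z$ of degree $1/d$, so $\lambda$ is given by a homogeneous alternating form $\bar A$ on $\bar Z$.

An alternating form in an odd number of variables has a vector of Pfaffians. This gives a monic polynomial of degree $2md$, independent of the basis:
$$p_{x,\lambda}(T)=\bar q\big(\op{Pf}(\bar A+T\bar B)\big).$$

This polynomial is the same for all minimal types of $\theta_m$. By \cite[Theorem 5.2]{MP1} and \cite{MP2}, any two of them are associate. After conjugation, they are therefore the reductions at two points $x,y$ of a single alternating form $A$ on $Z_m$. By convexity, $A$ has a reduction at every point $v$ of the segment $[x,y]$. For $v'$ close to $v$, the reduction at $v'$ is a limit of torus conjugates of the reduction at $v$. The polynomial is thus locally constant on the segment.

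By Jacquet's lemma, one minimal type restricts to $\lambda_0^{\otimes m}$ on the Levi subgroup $\GL_d^m$ and is trivial on its unipotent parts. For this type, $\bar A$ pairs two opposite maximal isotropic subspaces through $m$ copies of $\gamma^{-1}$. Up to the scaling of $T$, it follows that
$$p_{x,\lambda}(T)=(T^d-\varpi^{-1})^{2m}.$$

Now let $g$ fix $(x,\lambda)$, and write $2a$ for the rank of $g-1$. Averaging over the powers of $g$ splits $\bar Z$ into its fixed part and a part $\bar Z'$ of rank $2a$, orthogonally for both $\bar A$ and $\bar B$. The form $\bar B$ is nondegenerate on $\bar Z'$. Hence the Pfaffian of $\bar A+T\bar B$ on $\bar Z'$ is a divisor of $p_{x,\lambda}$ of degree $a$. Since $T^d-\varpi^{-1}$ is irreducible over $\F(\varpi)$, $d$ divides $a$.
\end{proof}

\begin{corollary}\label{free}
Let $Q\subset\SO(Z_m)$ be a finite group of odd order such that $d\nmid\op{rank}(g-1)$ for all $g\neq1$ in $Q$. Then $H_i(Q,M\otimes\theta_m)=0$ for every $R[Q]$-module $M$ and every $i>0$.
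\end{corollary}

\begin{proof}
Subdivide the building so that $P_x^+$ is constant on each facet $c$, and let $x_c$ be the barycenter. By \cite[Theorem 1.6]{BKV}, any finite set of vectors of $\theta_m$ is fixed by
$$\sum_{c\in\Sigma}(-1)^{\dim c}e_{P_{x_c}^+}$$
for all large finite convex subcomplexes $\Sigma$. Take $\Sigma$ to be $Q$-stable, and split each term into the projectors onto minimal types $(x_c,\lambda)$. By Proposition \ref{rank}, $Q$ permutes these types freely. The sum therefore has the form $\sum_{g\in Q}gug^{-1}$ with $u\in\op{End}_R(\theta_m)$. Such an operator acts by zero on higher homology, and it can be chosen to fix any given class.
\end{proof}

\section{The Kernel}

Scale the form on $S_d$ to have the Witt class of $\langle1\rangle$. Consider an orthogonal decomposition
$$Z_m=(U\otimes S_d)\oplus(W\otimes S_{d-1})\oplus V,$$
where $U$ and $V$ are quadratic and $W$ is symplectic, and let $(e,h,f)$ be the corresponding triple. Then
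$$\dim V=\dim W+1+kd,\qquad k=2m-\dim U-\dim W.$$
One has $\g_1^h=W\otimes\widetilde V$, where $\widetilde V$ is the sum of a fixed rescaling of $V$ and the product of $U$ with a fixed quadratic space of dimension $d-1$. Writing $\theta=\theta_m$, define the representation $\Omega$ of $\SO(V)\times\Mp(W)$ and the functor $\Theta$ by
$$\theta[h,f]=\Omega\otimes\omega_{W\otimes\widetilde V},\qquad\Theta(\sigma)=(\Omega\otimes\sigma)_{\Mp(W)}.$$
The representation $\Omega$ is genuine if $\dim V$ is odd, and it factors through $\Sp(W)$ otherwise. With $U$ and $W$ fixed, $V$ runs through a Witt tower, whose terms are distinguished by writing $V_k$, $\Omega_k$, $\Theta_k$.

The character $\chi=\chi_{\widetilde V}$ depends only on the discriminant of $U$ and the parity of its dimension. On the symplectic side, induction, Jacquet functors, and parameters of representations $\sigma$ are all taken relative to $\chi$. Thus $\rho\rtimes\sigma$ is induced from $\rho\chi\otimes\sigma$. For $\Mp(W)$ this amounts to a choice of additive character, and for $\Sp(W)$ to twisting the usual parameter by $\chi$.

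\subsection{Jacquet Modules}

Let $V=X\oplus V'\oplus X^*$ and $W=Y\oplus W'\oplus Y^*$, with $X$ and $Y$ isotropic of dimension $j$. Let $\Omega'$ and $\Theta'$ belong to $(U,W',V')$, and put
$$\Omega_M=C_c^\infty\big(\op{Isom}(X,Y)\big)\otimes\chi^{-1}\otimes\Omega'.$$

\begin{prop}\label{kudla}
The Jacquet modules of $\Omega$ have the following properties.
\begin{enumerate}[ \mbox{ } 1.]
\item Let $j<d$, with $W$ of any dimension. Up to twists by powers of $\nu$,
$$r_X\Omega\cong i_Y\Omega_M\quad\text{ and }\quad r_Y\Omega\cong i_X\Omega_M.$$
The twists are trivial if $\Theta'$ is nonzero on some irreducible complex representation. If only one of $X,Y$ exists, the Jacquet module along it is zero.
\item Let $\dim W<d\leq j$. The $\GL(X)$-cuspidal part of $r_X\Omega_{k,\C}$ is zero for $j>d$. For $j=d$, it is spanned by a copy of $\tau\nu^{(1-k)/2}\otimes\Omega_{k-2}$ contained in $r_X\Omega_k$.
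\end{enumerate}
\end{prop}

\begin{proof}
Let $z$ have weights $1,0,-1$ on $X,V',X^*$ (the first case) or on $Y,W',Y^*$ (the second case). Positive characters are ignored until the last step.

\emph{Step 1: a sheaf.} By Section \ref{weil}, $\theta[s_{0+},f]=\Omega\otimes\omega_{\mf a^0}$, where $\omega_{\mf a^0}$ includes a twist by $\chi$ in the second case. The elements entering by time 1 form the opposite nilradical in $\mf{so}(V)$ or $\mf{sp}(W)$. Taking the stalks at $0$ therefore replaces $\Omega$ by its Jacquet module.

By \eqref{tangent}, the remaining elements of $\mf t_f$ of negative weight form $\Hom(X,W)$ in the first case and $\Hom(Y,V)$ in the second. They enter at time $d-1$ and mature at time $d$. By Proposition \ref{small} and Lemma \ref{height}, the sheaves at times $1<t<d-1$ are supported at $0$. No degree passes through 1 for $d-1<t<d$. So the Jacquet module is the space of sections of a sheaf $\mathcal F$ on $\mf y_{d-1}$, with
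$$\mathcal F_x\otimes\omega_{\mf a^0}=N_{\mf a^-},\qquad N=\theta[s_d,f'],\qquad f'=f+x.$$
Here $\mf a^-$ is taken at time $d$. By Lemma \ref{height}, $\mathcal F_x=0$ unless $(f')^d=0$. The linear term of this equation gives $x\in\mf t_f$, and the quadratic term says that $x$ has isotropic image. Fix such an $x$, of rank $l$.

\emph{Step 2: a second path.} In the first case, $x$ joins a complement of its kernel to $x(X)\otimes S_{d-1}$. In the second, it joins the strings over a complement of its kernel to $x(Y)$. Either way, $f'$ has $l$ new strings of length $d$ spanning an isotropic subspace, together with $l$ dual strings. The other strings are those of $f$.

Write $s_d=h'+z'$, where $z'$ acts on each string by the mean of its degrees. On the new strings, $z'$ is $\pm1$ in the first case and $\pm(d-1)$ in the second. On the others, $z'=dz$. By \eqref{tangent}, an element of $\mf t_{f'}$ of negative weight has degree at most $-2$ at time 1 on the path $h'+tz'$. By Lemma \ref{height}, the sheaves at all times $t\geq1$ are supported at $0$.

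In particular, the radical $\mf r'$ of the form of $f'$ on $\g_1^{s_d}$ acts trivially on $N$. Let $E=\g_1^{s_d}/\mf r'$, and let $E^+$ and $E^0$ be its parts of positive and zero $z'$-weight. Following the path to the end gives
\begin{equation}\label{end}
N_{E^+}\cong(r_{z'}\theta)[h',f'].
\end{equation}
The Levi subgroup of $z'$ has a general linear factor of degree $ld$. It has another of degree $j-l$ in the first case and $(d-1)(j-l)$ in the second.

\emph{Step 3: comparison of the paths.} Since $\mf t_f$ has no element of degree $-1$ at time $d$, the sequence
$$\g_1^{s_d}\xrightarrow{\op{ad}f}\g_{-1}^{s_d}\xrightarrow{D_f}\op{End}(Z_m)$$
is exact. The same sequence for $f'$ is a complex, and it degenerates to this one under $z$. The ranks in the two sequences therefore agree, so $\dim\mf r'=\dim\mf r$. The form of $f'$ is nondegenerate on $\mf a^-\oplus\mf a^0\oplus\mf a^+$, again by degeneration, so this space may be identified with $E$. Since $x$ has weight $-1$, the orthogonal complement of $\mf a^-$ is still $\mf a^-\oplus\mf a^0$. Hence $N=\mathcal F_x\otimes\omega_E$.

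Consider the stabilizer of $x$ in the group acting on the Jacquet module. Its unipotent radical centralizes $f'$ and has positive degree at all times $t>1$ on the second path. By Lemma \ref{exchange} and \eqref{end}, this radical acts trivially on $N_{E^+}$, and so it acts on $\mathcal F_x$ by a character. That character is trivial, being invariant under the torus of $z'$.

The Levi factor of the stabilizer preserves two Lagrangians of $(E^0)^\perp$, namely $E^+$ and $\mf a^-\oplus(\mf a^0\cap E^+)$. By \eqref{lagr} and the mixed models, it follows in both cases that
\begin{equation}\label{stalk}
\mathcal F_x\otimes\chi\otimes\omega_{E^0}\cong(r_{z'}\theta)[h',f'].
\end{equation}

\emph{Step 4: the stalks.} Let $j<d$. By \eqref{jacq}, the right side of \eqref{stalk} vanishes unless $l=j$. In that case, replace $z'$ by a nearby element that separates the $j$ new strings; this does not change $N_{E^+}$. The path now ends at the Jacquet module along $\GL_d^j$, with Whittaker coinvariants taken on each factor. The result is $\theta_{m-j}[h,f]=\Omega'\otimes\omega_{E^0}$.

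A maximal unipotent subgroup of the diagonal $\GL_j$ acts trivially on this space, and the torus acts by a positive character. So $\GL_j$ acts by a positive character, and $\mathcal F_x=\chi^{-1}\otimes\Omega'$. The injective maps with isotropic image form one orbit, which gives the isomorphisms of the first part.

In the second part, $l<j$. By Step 3, the sections over the maps of a given rank $l>0$ are induced from the proper parabolic subgroup of $\GL(X)$ that preserves $\ker x$. The stalk at $0$ is $(r_X\theta)[h,f]$, with the Weil representation removed. It has no cuspidal part for $j>d$, and it is a twist of $\tau\otimes\Omega_{k-2}$ for $j=d$. The subrepresentation of $r_X\Omega_k$ generated by the $\lambda_0$-isotypic vectors maps isomorphically onto this quotient. It surjects because $I^+$ is a pro-2 group, and it injects because it is torsion-free and cuspidal.

\emph{Step 5: the exponents.} Along the path with $x=0$, each exchange trades a copy of $X^*$ for a copy of $X$, which multiplies the action of $\GL(X)$ by $\nu$. The initial passage to $\omega_{\mf a^0}$ contributes $\nu^{1/2}$ for each string of even length. A string of length $a>1$ thus accounts for $\nu^{(a-1)/2}$, against $\nu^{a/2}$ in the normalization of $r_X\theta$. The exponent in the second part is therefore
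$$\tfrac12-m+\tfrac12(\dim U+\dim W)=\tfrac12(1-k).$$

Let $\nu^a$ and $\nu^b$ be the twists in the first part, and suppose that $\Theta'(\sigma)\neq0$ with $\sigma$ irreducible. Take $\rho$ cuspidal and in general position, and compute $r_X\Theta(\rho\rtimes\sigma)$ from each isomorphism by the geometric lemma. The cuspidal constituents for $\GL(X)$ that vary with $\rho$ are $\rho\nu^a,\rho^\vee\nu^a$ in one computation and $\rho\nu^b,\rho^\vee\nu^{-b}$ in the other. Hence $a=b=0$.
\end{proof}

For $j<d$ and complex representations of finite length, the first part says that
\begin{equation}\label{comm}
r_X\Theta(\sigma)\cong(1\otimes\Theta')(r_Y\sigma),\qquad\Theta(\rho\rtimes\sigma')\cong\rho\rtimes\Theta'(\sigma').
\end{equation}
Once the twists are known to be trivial, this holds for all representations over $R$. The same formulas hold for the opposite parabolic subgroups.

\subsection{Whittaker Coefficients of the Kernel}

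Let $U^+$ and $U^-$ be the norm forms of the split and nonsplit quaternion algebras. They give two towers $V_k^\pm$, with $k$ even and the same $\chi$. For $\dim W=2n$, one has $\SO(V_0^\pm)=G^\pm$. In rank zero, $V_0^-$ does not exist, and the corresponding kernel is taken to be zero.

Let $(e_2,h_2,f_2)$ be a triple in $\mf{so}(V)$ with strings of length at most $d+1$, and follow the path $h+th_2$. The elements of $\mf{so}(V)$ of weight $-j$ enter at time $1/j$, and nothing else enters before time $(d-1)/d$. Take the stalk at $0$ for $j>2$ and the stalk at $f_2$ for $j=2$. By Lemma \ref{exchange},
\begin{equation}\label{stage}
\theta[s_{(1/2)+},f+f_2]\cong\Omega[h_2,f_2]\otimes\omega_{\mf a^0}.
\end{equation}
This identification, and the later ones before time 1, commute with the Heisenberg group of $E_2=\mf{so}(V)^{h_2}_1$.

First take $U=U^\pm$ and $k=\kappa$, where $\kappa=2n+4$. Then
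$$V_\kappa^\pm=(W_2\otimes S_{d+1})\oplus(U_2\otimes S_d)\oplus\langle1\rangle,$$
with $W_2\cong W$ and $U_2\cong U$. For the corresponding triple, define an exact functor $\Wh$, with values in representations of $\Mp(W_2)$, by $\Pi[h_2,f_2]=\Wh(\Pi)\otimes\omega_{E_2}$.

\begin{prop}\label{stable}
Under an identification of $\Mp(W_2)$ with $H$, the bimodule $\Wh(\Omega_\kappa^\pm)$ is $\HH(H)$. Hence $\Wh(\Theta^\pm_\kappa(\sigma))\cong\sigma$, naturally in $\sigma$.
\end{prop}

\begin{proof}
The only elements entering between times $1/2$ and 1 are the $x\in\Hom(W_2,W)$, which enter at time $(d-1)/d$. So \eqref{stage} is the space of sections of a sheaf with stalks $\theta[s_1,f']_{\mf a^-}$, where $f'=f+f_2+x$.

There are two routes of length $d$ from the top of $W_2\otimes S_{d+1}$ to its bottom. One uses $f_2$, and the other uses $x$, $f$, and the adjoint of $x$. The equation $(f')^d=0$ says that they cancel, that is, that $x$ is a similitude with a fixed multiplier. These $x$ form a torsor under both $\Sp(W)$ and $\Sp(W_2)$.

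For such an $x$, the element $f'$ has $2m$ strings of length $d$ and one of length 1, so $\mf t_{f'}=0$. The multiplicity space of the long strings is the sum of $U\oplus U_2$ and $2n$ hyperbolic planes, and it is therefore split. In the decomposition $s_1=h'+z'$, the element $z'$ has weights $\pm1$ on these planes and 0 elsewhere. As in Steps 2 and 4 above, the radical $\mf r'$ acts trivially, and a regular perturbation of $z'$ gives
$$\theta[s_1,f']\cong\theta_0\otimes\omega_E=\omega_E,\qquad E=\g_1^{s_1}/\mf r'.$$

The radical $\mf r'$ is $F^{2n}\otimes(U\oplus U_2)$. The radical $\mf r$ for $f$ at time 1 is $E_2\oplus(W\otimes U_2)\oplus(U\otimes W_2)$. Thus $\dim\mf r-\dim\mf r'=\dim E_2$. Also $\mf a^-\cap\mf r'=0$, because the component of highest weight of an element of $\mf r'$ commutes with $f$. By \eqref{degone}, the reduction of $E$ by $\mf a^-$ has the dimension of $\mf a^0\oplus E_2$. It contains that nondegenerate space, so the two are equal.

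The stalks of $\Wh(\Omega_\kappa^\pm)$ on the torsor are therefore free of rank one, and the proposition follows.
\end{proof}

\begin{corollary}\label{noeth}
Finitely generated genuine representations of $H$ over $R$ are noetherian.
\end{corollary}

\begin{proof}
Let $\sigma$ be finitely generated. Some finitely generated subrepresentation $\Pi$ of $\Theta_\kappa^+(\sigma)$ already has $\Wh(\Pi)=\sigma$. For $\sigma'\subset\sigma$, intersect $\Pi$ with the image of $\Theta^+_\kappa(\sigma')$. By exactness, $\Wh$ of this intersection is $\sigma'$. The ascending chain condition for $\sigma$ now follows from that for $\Pi$.
\end{proof}

Next write $U^\pm=U^{\pm}_\flat\oplus\langle1\rangle$. Let $\Theta_\flat^\pm$ be the functor for $U_\flat^\pm$ with $k=1$. It carries representations of $\Sp(W)$ to those of $\SO(V_0^\pm\oplus S_d)$, and its character $\chi$ does not depend on the sign. Take $f_2$ to be the string $S_d$, so that $\op{Bes}(\Pi)=\Pi[h_2,f_2]$ is the Bessel module for $G^\pm$.

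\begin{prop}\label{seesaw}
There is a Weil representation $\omega$ of $H$, independent of the sign, such that $\op{Bes}(\Theta_\flat^\pm(\rho))\cong\Theta_0^\pm(\omega\otimes\rho)$.
\end{prop}

\begin{proof}
Nothing enters between times $1/2$ and 1, so \eqref{stage} equals $\theta[h+h_2,f+f_2]_{\mf a^-}$. The sum of the two triples is the triple that defines $\Omega_0^\pm$. In $\g_1^{h+h_2}$, the string $S_d$ contributes the product of $W$ with a quadratic space of dimension $d-1$. Within that space, $\mf a^-$ corresponds to an isotropic subspace of dimension $(d-3)/2$, and the reduction is a plane. One anisotropic line of the plane belongs to $\mf a^0$. The orthogonal line gives $\omega$, and $\op{Bes}(\Omega_\flat^\pm)\cong\Omega_0^\pm\otimes\omega$.
\end{proof}

\section{The Equivalence for $\Mp_{2\lowercase{n}}(F)$}

In this section, $A=\HH(G^+)\times\HH(G^-)$ and $B=\HH(H)$. Without decoration, $\Omega=\Omega_0^+\oplus\Omega_0^-$ and $\Theta=\Omega\otimes_B-$. The statements apply equally to all ranks less than $n$.

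\subsection{Cuspidal Representations}

Coefficients are complex in this subsection. Let $\sigma$ be irreducible and cuspidal, and allow any of the spaces $U^\pm$, $U_\flat^\pm$. By Proposition \ref{kudla}, the only Jacquet module of $\Theta_k(\sigma)$ with a $\GL_j$-cuspidal part is the one with $j=d$, and that part is
\begin{equation}\label{tower}
\tau\nu^{(1-k)/2}\otimes\Theta_{k-2}(\sigma).
\end{equation}

\begin{lemma}\label{param}
If $\Sigma$ is an irreducible cuspidal subquotient of $\Theta_k(\sigma)$, then $k\leq2$ and $\phi_\Sigma=\phi_\sigma\oplus(\tau\boxtimes S_k)$.
\end{lemma}

\begin{proof}
Let $\rho\boxtimes S_a\subset\phi_\sigma$ with $a$ maximal, and put $b=(a+1)/2$. By (L1), some constituent $\Pi$ of $\rho\nu^b\rtimes\sigma$ has Jacquet module exactly $\rho\nu^b\otimes\sigma$. Since $\dim\rho<d$, formula \eqref{comm} shows that $\Theta_k(\Pi)$ has Jacquet module $\rho\nu^b\otimes\Theta_k(\sigma)$. This contains $\rho\nu^b\otimes\Sigma$ and has no term in $\rho\nu^{-b}$. So $\rho\nu^b\rtimes\Sigma$ is reducible, and (L1) gives $\phi_\sigma\subset\phi_\Sigma$.

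For $k\geq1$, the same reasoning applied to \eqref{tower} for $\Theta_{k+2}(\sigma)$ gives $\tau\boxtimes S_k\subset\phi_\Sigma$. These summands fill the dimension of $\phi_\Sigma$. As $\tau$ is too large to occur in $\phi_\sigma$, the absence of gaps forces $k\leq2$.
\end{proof}

\begin{prop}\label{cusp}
The functor $\Theta$ gives a parameter-preserving bijection from the irreducible genuine cuspidal representations of $H$ to the irreducible cuspidal representations of $G^+$ and $G^-$. If $\Theta_0^\epsilon(\sigma)\neq0$, then every $\Theta_k^\epsilon(\sigma)$ is irreducible.
\end{prop}

\begin{proof}
For a cuspidal representation $\Sigma$ of $\SO(V_{k'}^\epsilon)$ and $k\geq k'$, let $L_k(\Sigma)$ be the Langlands subrepresentation of
$$\tau\nu^{(1-k)/2}\times\dots\times\tau\nu^{-(k'+1)/2}\rtimes\Sigma.$$
By \eqref{tower}, the constituents of $\Theta_k^\epsilon(\sigma)$ are the $L_k(\Sigma)$, where $\Sigma$ runs with multiplicity over the cuspidal constituents of the $\Theta_{k'}^\epsilon(\sigma)$ with $k'\leq k$. Lemma \ref{param} leaves only finitely many possible $\Sigma$, so $\Theta_k^\epsilon(\sigma)$ is a union of representations of finite length. By Proposition \ref{stable}, exactly one of these $\Sigma$, counted with multiplicity, has $\Wh(L_\kappa(\Sigma))\neq0$. It satisfies $\Wh(L_\kappa(\Sigma))\cong\sigma$.

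Fix a discrete symplectic parameter $\phi$ of dimension $2n$ with no gaps. The map $(\sigma,\epsilon)\mapsto\Sigma$, on pairs with $\phi_\sigma=\phi$, is injective. Its values are cuspidal representations with parameter $\phi$ or $\phi\oplus(\tau\boxtimes S_2)$. By (L2), the source has at least $2c(\phi)$ elements and the target has exactly $2c(\phi)$. So the map is bijective, and there are exactly $c(\phi)$ representations $\sigma$.

In particular, $\Wh(L_\kappa(\Sigma))$ is nonzero for every $\Sigma$ allowed by Lemma \ref{param}. Each tower of $\sigma$ therefore has just one cuspidal constituent, which proves the last assertion. It also follows that each cuspidal representation with parameter $\phi$ equals $\Theta_0^\epsilon(\sigma)$ for exactly one pair. By counting, it remains to show that $\pi^+=\Theta_0^+(\sigma)$ and $\pi^-=\Theta_0^-(\sigma)$ are not both nonzero.

Suppose that they are. The representation $\omega\otimes\sigma^\vee$ of $\Sp(W)$ is projective and nonzero. One of its Jacquet modules has a nonzero projective component in a cuspidal block, and this component maps onto every irreducible object of the block. Hence there is a surjection $\omega\otimes\rho\to\sigma$ with
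$$\rho=\rho_1\times\dots\times\rho_l\rtimes\sigma_0$$
induced from a unitary cuspidal representation.

By Proposition \ref{kudla}, $\Theta_\flat^\pm(\sigma_0)$ is cuspidal, its quadratic space having dimension less than $2d$. By Lemma \ref{param} and \eqref{comm}, both $\Theta_\flat^+(\rho)$ and $\Theta_\flat^-(\rho)$ are then direct sums of irreducible tempered representations with one and the same parameter. By Proposition \ref{seesaw}, their Bessel modules map onto $\pi^+$ and $\pi^-$, which both have parameter $\phi$. This gives a nonzero multiplicity on each of the two pure inner forms, contrary to (L3).
\end{proof}

\subsection{Flatness}

\begin{prop}\label{flat}
The bimodule $\Omega$ is flat over $A$ and over $B$.
\end{prop}

\begin{proof}
Consider one summand $\Omega_0^\epsilon$, and let $\Gamma$ be $G^\epsilon$ or $H$. This summand is $R$-flat, so it suffices to show that the smooth homology groups $T_i(M)=H_i(\Gamma,M\otimes\Omega_0^\epsilon)$ vanish for $i>0$. Use induction on the rank.

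Let $g\in\Gamma$ be nontrivial of odd order. The rank of $g-1$ on $Z_m$ is $a$ or $(d-1)a$, with $0<a\leq2n$, so it is not divisible by $d$. For a finite subgroup $Q$ of odd order, $\Omega_0^\epsilon$ is a filtered colimit of $Q$-summands of $\theta\otimes\omega^\vee_{W\otimes\widetilde V}$. By Corollary \ref{free}, $M\otimes\Omega_0^\epsilon$ has no higher homology for $Q$. The Sylow subgroups at odd primes of a compact open subgroup are finite, so the same holds for compact open subgroups. The chain complex of the building now gives $T_i=0$ for $i>n$.

Suppose that $i\geq1$ is maximal with $T_i\neq0$. Then $T_i$ is left exact, so the class of $M$ with $T_i(M)=0$ is closed under subobjects, extensions, and filtered unions. By Proposition \ref{kudla} and induction, the proper Jacquet modules of $\Omega_0^\epsilon$ are flat over the Levi subgroups. By Shapiro's lemma, the class contains every properly induced representation.

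The kernel of $M\to\bigoplus_Pi_Pr_PM$ is cuspidal, so only cuspidal $M$ remain. Filtering the torsion of $M$ and embedding the torsion-free quotient in $M_L$, one reduces to the case in which $M$ is finitely generated over a field $\mathbf k$, which is $L$ or a residue field of $R$.

Such an $M$ is admissible and has compactly supported matrix coefficients. Its generators embed $M^\vee$ in a finite sum of modules $\HH(\Gamma)_{\mathbf k}e_K$. By Section \ref{reps} and Corollary \ref{noeth}, $M^\vee$ is finitely generated. In turn, $M$ embeds in a finite sum of such modules. The functor $T_i$ vanishes on them, so $T_i(M)=0$. Thus $T_i=0$, a contradiction.
\end{proof}

\subsection{Hecke Algebras}

It will now be shown, by induction on the rank, that $\Omega$ is invertible. In rank zero, the path used in Proposition \ref{stable} gives $\Omega=\theta_0=R$. Assume the result in smaller ranks. The twists in Proposition \ref{kudla} are then trivial for $\Omega$, and the functors $\Theta_M=1\otimes\Theta'$ for the maximal Levi subgroups are equivalences.

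\begin{lemma}\label{complex}
The bimodule $\Omega_\C$ is invertible.
\end{lemma}

\begin{proof}
Work over $\C$. The functor $\Theta$ is exact by Proposition \ref{flat}. It is nonzero on every irreducible representation by Proposition \ref{cusp} and \eqref{comm}, so it is faithful.

The source has a family of finitely generated projective generators consisting of the irreducible cuspidal representations and the representations $P=i(P_M)$, with $P_M$ finitely generated and projective on a maximal Levi subgroup. The functor $\Theta$ carries these to the corresponding generators of the target. It therefore suffices to show that
$$\Hom(P,\sigma)\to\Hom(\Theta P,\Theta\sigma)$$
is bijective for each generator $P$ and all $\sigma$.

For cuspidal $P$, this follows from Proposition \ref{cusp}, since $\Theta$ respects the decomposition into cuspidal and noncuspidal parts. For $P=i(P_M)$, second adjointness gives natural isomorphisms
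$$\Hom(\Theta P,\Theta\sigma)\cong\Hom(\Theta_MP_M,\Theta_M\bar r\sigma)\cong\Hom(P,\sigma).$$
By Yoneda's lemma, the map in question is composition with an endomorphism of $P$. That endomorphism is surjective because $\Theta$ is faithful, and it is then bijective because $P$ is noetherian.
\end{proof}

\begin{lemma}\label{finite}
Each $e_K\Omega$ is finitely generated over $B$, and each $\Omega e_K$ is finitely generated over $A$.
\end{lemma}

\begin{proof}
For a representation $\Pi$ of $G^\pm$, let $I(\Pi)$ be the representation of $\SO(V_\kappa^\pm)$ induced from $\tau\nu^{(1-\kappa)/2}\otimes\dots\otimes\tau\nu^{-1/2}\otimes\Pi$ through the opposite parabolic subgroup. Proposition \ref{kudla} and second adjointness over $R$ give $B$-linear maps $\alpha^\pm:I(\Omega_0^\pm)\to\Omega_\kappa^\pm$. By Proposition \ref{stable}, these give
$$\beta^\pm:\Wh\big(I(\Omega_0^\pm)\big)\to B.$$

Let $N=N^+\oplus N^-$ be the common kernel of all $B$-linear maps $\Omega\to B$; it is a sub-bimodule. The module $\Wh(I(\Pi))$ is spanned by the images of $R$-linear maps $\Pi\to\Wh(I(\Pi))$ that are natural in $\Pi$. Such maps are obtained from functions supported on one small double coset, by fixing vectors in the copies of $\tau$ and in $\omega_{E_2}^\vee$. Hence $\beta^\pm$ vanishes on $\Wh(I(N^\pm))$.

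Suppose that $N\neq0$. By Lemma \ref{complex}, $N_\C=\Omega_\C J$ for a nonzero two-sided ideal $J$ of $B_\C$. There is an irreducible $\sigma=\rho_1\times\dots\times\rho_l\rtimes\sigma_0$, induced from a cuspidal representation in general position, with $J\sigma=\sigma$. Choose $\epsilon$ with $\Theta_0^\epsilon(\sigma_0)\neq0$. By \eqref{comm} and Proposition \ref{cusp},
$$\Theta_\kappa^\epsilon(\sigma)=\rho_1\times\dots\times\rho_l\rtimes\Theta_\kappa^\epsilon(\sigma_0)$$
is irreducible. The map $\alpha^\epsilon\otimes\sigma$ is adjoint to the inclusion of a nonzero direct summand, so it is surjective. Hence $\beta^\epsilon\otimes\sigma$ is surjective. But $N\otimes_B\sigma$ maps onto $\Omega\otimes_B\sigma$, so $\beta^\epsilon\otimes\sigma=0$. This contradiction shows that $N=0$.

Over $\C$, the module $e_K\Omega$ lies in finitely many Bernstein blocks and has finite generic length in each, while each block of $B_\C$ is torsion-free over its center. So finitely many of the maps $\Omega\to B$ already have zero common kernel on $e_K\Omega$. They embed $e_K\Omega$ in a finite sum of modules $e_{K'}B$, and Corollary \ref{noeth} gives the first assertion.

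For the second, consider the map
$$\Omega e_K\to\bigoplus_Pi_Pr_P(\Omega e_K),$$
where $P$ runs over the standard maximal parabolic subgroups of $G^\pm$. The target is finitely generated by Proposition \ref{kudla}, the inductive hypothesis, and Section \ref{reps}. So the image is finitely generated. The kernel is cuspidal, and its complexification has finite length. Since $N=0$, the $R$-linear forms on $\Omega$ separate points, and by averaging so do the smooth ones. Finitely many of these embed the kernel, through matrix coefficients, in a finite sum of modules $Ae_{K'}$. The kernel is therefore finitely generated as well.
\end{proof}

Taken together, these results give the main theorem.

\begin{theorem}\label{main}
Let $F$ be a finite extension of $\Q_2$, and let $R'$ be a commutative algebra over $\Z[1/2,\mu_{2^\infty}]$. For every $n$, the functor $\sigma\mapsto(\Omega\otimes\sigma)_H$ is an equivalence
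$$\Rep_{R'}^{\rm gen}\big(\Mp_{2n}(F)\big)\longrightarrow\Rep_{R'}(G^+)\times\Rep_{R'}(G^-).$$
It commutes with normalized parabolic induction and Jacquet functors. Over $\C$, it preserves the Langlands parameters of cuspidal representations.
\end{theorem}

\begin{proof}
By Proposition \ref{flat} and Lemma \ref{finite}, the modules $\Omega e_K$ and $e_K\Omega$ are flat and finitely generated. Both categories are locally noetherian, so these modules are finitely presented and hence projective. By Lemma \ref{complex} and Proposition \ref{broue}, $\Omega$ is invertible, which completes the induction. Invertibility and the isomorphisms of Proposition \ref{kudla} persist under extension of scalars. The last assertion is Proposition \ref{cusp}.
\end{proof}

\begin{corollary}
Over any $R'$ as above, the genuine Bernstein center of $\Mp_{2n}(F)$ is the product of the Bernstein centers of $G^+$ and $G^-$. For every odd prime $\ell$, the irreducible genuine $\overline\F_\ell$-representations of $\Mp_{2n}(F)$ correspond bijectively to the irreducible $\overline\F_\ell$-representations of $G^+$ and $G^-$. The bijection preserves cuspidality, supercuspidality, extension groups, blocks, and decomposition numbers.
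\end{corollary}

\begin{proof}
Only the decomposition numbers need comment. The equivalence over $\overline\Z_\ell$ and its inverse are exact and commute with extension of scalars. They preserve admissible lattices, because $e_K\Omega$ and $\Omega e_K$ are finitely generated and projective. Hence they commute with reduction modulo $\ell$.
\end{proof}

Over $\C$, and for the additive character determined by $\chi$, the equivalence matches the blocks of the even and odd Weil representations with the Iwahori blocks of $G^+$ and $G^-$, as in \cite{Wo} and \cite{TW}. It is not claimed to induce the particular algebra isomorphisms of those papers. The method says nothing about odd $p$, where $\GL_d(F)$ has no self-dual cuspidal representation of odd degree $d>1$ \cite{Pr}.

\end{document}
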